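\documentclass[11pt,a4paper,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amsthm,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\newcommand{\be}{\begin{equation}}
\newcommand{\ee}{\end{equation}}
\newcommand{\R}{\mathbb R}
\newcommand{\cL}{\mathcal L}
\newcommand{\cG}{\mathcal G}
\newcommand{\cB}{\mathcal B}
\newcommand{\vr}{\varrho}
\newcommand{\vs}{\varsigma}
\newcommand{\step}[1]{\medskip\noindent\textbf{step #1}}

\title[Type II blow up at prescribed points]{Type II blow up at prescribed points for the semilinear heat equation in the whole Joseph--Lundgren range}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study $\partial_tu=\Delta u+|u|^{p-1}u$ in dimension $d\geq 11$, on $\R^d$ or on a smooth bounded domain. For every real $p\geq p_{JL}$, the Joseph--Lundgren endpoint included, we construct solutions which concentrate the ground state simultaneously at any prescribed finite set of points, with an independently chosen sign and type II speed at each point. This extends a theorem of Collot, which requires an odd integer $p>p_{JL}$ and a non degeneracy condition, and gives one approximately located point. We also construct anisotropic singularities whose scale is given by a prescribed polynomial. They show that the integer which quantizes the radial speeds can be replaced by any rational number that is large compared with its denominator. The proof builds local approximate solutions of infinite order by comparison, and corrects them into exact solutions using a Hardy bound on the linearized potential.
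\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{The semilinear heat equation}

Let $\Omega$ be either $\R^d$ or a smooth bounded domain of $\R^d$, and let $p>1$. This paper concerns
\be\label{NLH}
(NLH)\quad\left\{\begin{array}{l}\partial_tu=\Delta u+f(u),\qquad f(u):=|u|^{p-1}u,\\ u(0)=u_0,\qquad u=0\ \text{ on }\partial\Omega.\end{array}\right.
\ee
We set $m:=\frac2{p-1}$, so that the critical Sobolev exponent is $s_c:=\frac d2-m$. A blow-up at time $T$ is of type I if $(T-t)^{m/2}\|u(t)\|_{L^\infty}$ stays bounded, and of type II otherwise.

We will use ground states of several dimensions $n\leq d$. Assume
$$
n\geq 11,\qquad p\geq p_{JL}(n):=1+\frac4{n-4-2\sqrt{n-1}}.
$$
The ground state $Q=Q^{(n)}$ is the radial solution of $\Delta Q+Q^p=0$ in $\R^n$ with $Q(0)=1$. Its dilates and the singular steady state are
$$
Q_\lambda(r):=\lambda^{-m}Q(r/\lambda),\qquad U(r):=c_\infty r^{-m},\qquad c_\infty^{p-1}:=m(n-2-m).
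$$
The following numbers depend on $(n,p)$:
\be\label{numerology}
\triangle:=(n-2)^2-4pc_\infty^{p-1},\qquad\gamma:=\tfrac12(n-2-\sqrt\triangle),\qquad\alpha:=\gamma-m.
\ee
One has $\alpha>2$ and $\triangle\geq0$, with $\triangle=0$ exactly when $p=p_{JL}(n)$.

\subsection{Blow-up for (NLH)}

For $p>p_{JL}(d)$, Herrero and Vel\'azquez \cite{HV} discovered radial solutions concentrating $Q$ at the scales $(T-t)^{\ell/\alpha}$, where $\ell>\alpha/2$ is an integer; see also \cite{Mi04,MS}. Under suitable assumptions these are the only radial type II speeds \cite{Ma,Mi07}, and radial type II blow-up does not occur for $\frac{d+2}{d-2}<p<p_{JL}$ \cite{MM}. Seki constructed radial type II solutions for $p=p_{JL}$ \cite{Se18}, and also at the Lepin exponent, where the neutral case $2\ell=\alpha$ arises \cite{Se20}.

Collot \cite[Theorem 1.1]{Co} removed the radial symmetry. He assumes that $p>p_{JL}$ is an odd integer and that a non degeneracy condition holds. In any smooth bounded domain he then obtains a solution with one of the above speeds, concentrating at one point close to a given one, and he describes its Sobolev norms. In his comments he indicates that an exact location, several points and the removal of the non degeneracy condition should be within reach of his method. He also explains that for other powers the lack of smoothness of $f$ restricts the values of $\ell$ that the method can treat.

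Collot, Merle and Rapha\"el \cite{CMR} then found cylindrically symmetric solutions on $\R^{n+1}$ concentrating $Q^{(n)}$ at an isolated point, assuming $p\geq3$ and a lower bound on $\triangle$. Their smallest scale is $(T-t)^{\ell/\alpha(n,p)}$, again with $\ell$ an integer. Other non radial type II solutions are built on energy critical bubbles of lower dimension, for particular powers and in symmetric domains \cite{DMW21,DMWZ}. Quittner and Souplet \cite{QS} recently obtained arbitrarily fast blow-up along a sequence of times for all $p>\frac{d+2}{d-2}$. Their solutions blow up at space infinity and not at a finite point.

\subsection{Outlook on related problems}

Blow-up at finitely many prescribed points goes back to Merle \cite{Me} in the type I setting. Type II analogues are known for energy critical problems \cite{DMW19,WYZZ}. The graphs of the $Q_\lambda$ foliate the region below $U$, just as the Hardt--Simon leaves foliate one side of an area minimizing cone. Sz\'ekelyhidi \cite{Sz} built minimal hypersurfaces with an isolated singularity and a cylindrical tangent cone by inserting in each slice a leaf of polynomially varying parameter. Theorem \ref{thm2} below is a parabolic counterpart of that picture.

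\subsection{Statement of the results}

In the first theorem $n=d$.

\begin{theorem}[Type II blow-up at prescribed points]\label{thm1}
Let $d\geq11$ and let $p\geq p_{JL}(d)$ be real. For $1\leq j\leq J$ choose distinct points $x_j\in\Omega$, signs $\iota_j=\pm1$, constants $c_j>0$ and integers $\ell_j>\alpha/2$. Set
\be\label{law}
\lambda_j(t):=\begin{cases}c_j(T-t)^{\frac{\ell_j}\alpha}&\text{if }p>p_{JL},\\[2pt] c_j(T-t)^{\frac{\ell_j}\alpha}\,|\log(T-t)|^{-\frac{2\ell_j}{\alpha(2\ell_j-\alpha)}}&\text{if }p=p_{JL}.\end{cases}
\ee
Then for every small enough $T>0$ there is $u_0\in C_c^\infty(\Omega)$, nonnegative if all the $\iota_j$ equal $1$, such that the solution of \eqref{NLH} blows up at time $T$ and stays bounded outside any neighborhood of $\{x_1,\dots,x_J\}$. Moreover, let $\chi_j$ be a cut-off equal to $1$ near $x_j$, with small enough support. Then:

\noindent\emph{(i) Profile and speed:} $\|\chi_ju(t)\|_{L^\infty}=\lambda_j(t)^{-m}(1+o(1))$, and
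$$
\lim_{(t,x)\to(T,x_j)}\frac{u(t,x)}{Q_{\lambda_j(t)}(|x-x_j|)}=\iota_j .
$$
\emph{(ii) Convergence above scaling:} for every $s>s_c$,
$$
\lim_{t\to T}\lambda_j(t)^{s-s_c}\big\|\chi_j\big(u(t)-\iota_jQ_{\lambda_j(t)}(|\cdot-x_j|)\big)\big\|_{\dot H^s}=0.
$$
\emph{(iii) Subcritical norms:} $\limsup_{t\to T}\|\chi_ju(t)\|_{H^s}<+\infty$ for $0\leq s<s_c$.

\noindent\emph{(iv) Critical norm:} for some $c(d,p)>0$,
$$
\|\chi_ju(t)\|_{H^{s_c}}=c(d,p)\sqrt{\ell_j|\log(T-t)|}\,(1+o(1)).
$$
\end{theorem}

In the second theorem the scale also depends on a variable $z\in\R^{d-n}$.

\begin{definition}[Admissible polynomials]\label{def:adm}
Let $11\leq n\leq d$, $p>p_{JL}(n)$ and $\theta_0:=\min(\alpha,\sqrt\triangle)$. A polynomial $a(t,z)$ on $\R\times\R^{d-n}$ is admissible if there are $C$, $\nu$ and $\sigma$ such that, for $t\leq0$ and $\vs:=(|t|+|z|^2)^{1/2}$ small,
\be\label{adm}
C^{-1}\vs^{\nu+\sigma}\leq a(t,z)\leq C\vs^\nu,\qquad 0\leq\sigma<\frac{\theta_0}{1+\theta_0}\Big(\frac\nu\alpha-1\Big).
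\ee
\end{definition}

\begin{theorem}[Blow-up with a prescribed polynomial scale]\label{thm2}
For $1\leq j\leq J$ choose distinct points $x_j\in\Omega$, signs $\iota_j$, dimensions $11\leq n_j\leq d$ with $p>p_{JL}(n_j)$, orthonormal coordinates $x-x_j=(x',z)\in\R^{n_j}\times\R^{d-n_j}$ and admissible polynomials $a_j$. Then for every small enough $T>0$ there is $u_0\in C_c^\infty(\Omega)$, nonnegative if all the $\iota_j$ equal $1$, such that the solution of \eqref{NLH} blows up at time $T$, stays bounded outside any neighborhood of $\{x_1,\dots,x_J\}$, and satisfies
$$
\lim_{(t,x)\to(T,x_j)}\frac{u(t,x)}{Q^{(n_j)}_{\lambda_j(t,z)}(|x'|)}=\iota_j,\qquad\lambda_j(t,z):=a_j(t-T,z)^{1/\alpha(n_j,p)}.
$$
\end{theorem}

\begin{corollary}[Rational speeds]\label{cor}
Let $d\geq12$ and $p>p_{JL}(d-1)$. There is $C_*(d,p)$ with the following property. If $q$ is a rational number with denominator $j$ and $q\geq C_*j$, then for any $x_0\in\Omega$ some positive solution of \eqref{NLH} blows up at $x_0$ only, with
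$$
\|u(t)\|_{L^\infty}=(T-t)^{-\frac2{p-1}\frac q{\alpha(d-1,p)}}(1+o(1)).
$$
\end{corollary}

\noindent{\it Comments on the results}

\medskip\noindent{\it 1. On the assumptions.} Theorem \ref{thm1} has no arithmetic condition on $p$, and no upper bound on $\ell_j$ or on $s$. By \cite{MM}, its range of powers is the whole supercritical range in which radial type II blow-up is possible. The norms are localized because $f$ is in general not smooth at $0$. If $p$ is an odd integer, all derivatives of $u$ stay bounded away from the $x_j$ as $t\to T$, so the cut-offs play no role and one recovers the estimates on $\Omega$ of \cite{Co}. The radial mechanisms themselves are due to \cite{HV,Se18}, but our proof does not use these works.

\medskip\noindent{\it 2. Anisotropic profiles.} Any parabolically homogeneous polynomial of degree $2\ell>\alpha$ which is positive on $\{t\leq0\}\setminus\{0\}$ is admissible, with $\sigma=0$. The scale function found in \cite{CMR} is one of them. Theorem \ref{thm2} produces all of them, for any $d-n$, any $p>p_{JL}(n)$ and any domain.

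\medskip\noindent{\it 3. Quantization.} In view of \cite{CMR} one could expect every power law to come from a radial problem in some dimension $n\leq d$. Corollary \ref{cor} shows that this is false. Indeed the numbers $\ell/\alpha(n,p)$ lie in finitely many arithmetic progressions, while the number of allowed values of $q$ in $[x,x+1]$ tends to infinity with $x$.

\medskip\noindent{\it 4. What is not proved.} We do not classify the non radial speeds, and we do not exclude a non radial concentration of $Q$ for $p<p_{JL}$. The neutral case $2\ell=\alpha$ and the endpoint $p=p_{JL}(n)$ with $n<d$ are not treated.

\subsection{Notations}

From now on the blow-up time is $0$, and $t<0$. In Sections \ref{sec:Q} and \ref{sec:app} we fix $n$, set $k:=d-n\geq0$, and write $x=(x',z)\in\R^n\times\R^k$,
$$
r:=|x'|,\qquad\vs:=(|t|+|z|^2)^{1/2},\qquad\vr:=(\vs^2+r^2)^{1/2},\qquad\tau:=-\log|t|.
$$
In the degree of a polynomial, $t$ counts twice. The smooth cut-off $0\leq\chi\leq1$ equals $1$ on $[0,1]$ and $0$ on $[2,+\infty)$. We write $A\lesssim B$ for $A\leq CB$, where $C$ may depend on the data of the theorems but, unless stated otherwise, not on the small parameters $R$ and $T$. We write $A\approx B$ if $A\lesssim B\lesssim A$. A function is $O(\vr^\infty)$ if it is $O(\vr^M)$ for every $M$.

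\subsection{Strategy of the proof}

\noindent\emph{(i) The outer problem.} As in \cite{HV}, we linearize at $U$. The function $r^\gamma(U-u)$ solves a heat equation in the effective dimension $2+\sqrt\triangle$, with a monotone absorption. We truncate the absorption and solve by Schauder's theorem. To obtain a solution vanishing at the origin we subtract from the heat kernel its Taylor polynomial, a device which goes back to Bers \cite{Be}.

\noindent\emph{(ii) The inner problem.} In a thin tube around $\{r=0\}$, ground states with a slowly varying scale are sub- and supersolutions. They show that the truncation is inactive up to an error $O(\vr^\infty)$.

\noindent\emph{(iii) From approximate to exact solutions.} We cut the local profiles and add them. The error is still $O(\vr^\infty)$, and we look for a remainder of size $\vr^N$ with $N$ large, in the spirit of \cite{BW}. For such a remainder the nonlinearity only adds a bounded potential. No modulation is needed, and $f'$ only has to be H\"older continuous. The linearized potential lies below the Hardy potential up to a self-similar term, so only finitely many modes decay too slowly. They are removed by a Lyapunov--Perron formula and Brouwer's theorem.

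\medskip
Section \ref{sec:Q} contains the tools, and Section \ref{sec:app} carries out (i) and (ii). In Section \ref{sec:main} we state the main Proposition \ref{pr:main}, which is (iii), and deduce the theorems. It is proved in Section \ref{sec:proof}, with a linear lemma placed in Appendix \ref{app}.

\section{Preliminaries on $Q$ and $\cL$}\label{sec:Q}

Let $D:=n-2\gamma=2+\sqrt\triangle\geq2$ and
$$
\cL:=\partial_t-\partial_r^2-\frac{D-1}r\partial_r-\Delta_z .
$$
Since $\gamma(n-2-\gamma)=pc_\infty^{p-1}$, a function $u(t,r,z)\geq0$ solves $\partial_tu=\Delta u+u^p$ in $\{r>0\}$ if and only if $h:=r^\gamma(U-u)$ solves
\be\label{eqh}
\cL h=-F(r,h),\qquad F(r,h):=r^{\alpha-2}\mathcal F(r^{-\alpha}h),
\ee
where $\mathcal F(s):=(c_\infty-s)^p-c_\infty^p+pc_\infty^{p-1}s$. The function $\mathcal F$ increases on $[0,c_\infty]$, and $0\leq\mathcal F(s)\lesssim s^2$ for $|s|\leq c_\infty$. Hence for $|h|\leq c_\infty r^\alpha$ and $0\leq\theta\leq\alpha$,
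\be\label{bdF}
0\leq F(r,h)\lesssim|h|^{1+\theta/\alpha}r^{-2-\theta}\lesssim r^{\alpha-2}.
\ee

\subsection{Properties of the ground state}

Set $g_\mu:=r^\gamma(U-Q_\mu)$ and $g:=g_1$, so that $g_\mu(r)=\mu^\alpha g(r/\mu)$. The next lemma is classical.

\begin{lemma}[Asymptotics of the ground state, \cite{GNW,Li,Wa}]\label{lem:Q}
Let $p\geq p_{JL}(n)$. Then $0<Q<U$, and there are $a_*,\kappa_0>0$ such that, as $r\to+\infty$,
$$
g(r)=a_*+O(r^{-\kappa_0})\ \text{ if }p>p_{JL},\qquad g(r)=a_*\log r+O(1)\ \text{ if }p=p_{JL}.
$$
\end{lemma}

\begin{lemma}[Variation of the scale]\label{lem:Z}
Let $Z:=mQ+rQ'$.

\noindent(i) One has $0<Z\lesssim(1+r)^{-m-1}$, the function $r^\gamma Z$ increases, and $b:=-rZ'/Z$ takes its values in $[0,\gamma]$. In particular $Q_\mu$ decreases with $\mu$, and
\be\label{gap}
\mu\partial_\mu g_\mu(r)\gtrsim\mu^\alpha\qquad\text{for }r\geq\mu.
\ee
(ii) If $\phi(t,x)$ is smooth and $\mu=e^\phi$, then $v:=Q_{\mu(t,x)}(r)$ satisfies
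\be\label{barrier}
\partial_tv-\Delta v-v^p=-\mu^{-m}Z\Big[\partial_t\phi-\Delta\phi+\frac{2b}r\partial_r\phi-(b-m)|\nabla\phi|^2\Big],
\ee
where $Z$ and $b$ are evaluated at $r/\mu$.

\noindent(iii) If $p=p_{JL}$, then $\int_0^\rho F(r,g_\mu)\,r\,dr=\mu^\alpha\big(a_*+O(\mu/\rho)\big)$ for $\rho\geq\mu$.
\end{lemma}

\begin{proof}
(i) One has $\Delta Z+pQ^{p-1}Z=0$ and $Z(0)=m$. Thus $\zeta:=r^\gamma Z$ solves
$$
(r^{D-1}\zeta')'=p\,r^{D-1}(U^{p-1}-Q^{p-1})\zeta .
$$
It is positive and increasing near $0$, hence everywhere. This gives $Z>0$ and $b\leq\gamma$. Then $Z$ is superharmonic, so $Z'\leq0$ and $b\geq0$. By \eqref{eqh}, $(r^{D-1}g')'=r^{D-1}F(r,g)\geq0$, so $g'\geq0$. Therefore $Z=\alpha r^{-\gamma}g-r^{1-\gamma}g'\leq\alpha r^{-\gamma}g$, which gives the decay because $\alpha>2$. Finally $\mu\partial_\mu g_\mu=\mu^\alpha\zeta(r/\mu)$.

(ii) The function $\Phi(r,\phi):=Q_{e^\phi}(r)$ satisfies $\Phi_\phi=-\mu^{-m}Z$, $r\Phi_{r\phi}=-b\Phi_\phi$ and $\Phi_{\phi\phi}=(b-m)\Phi_\phi$. Apply the chain rule.

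(iii) By scaling take $\mu=1$. As $D=2$, the integral equals $\rho g'(\rho)$. Its tail is $O(\rho^{-1})$ by \eqref{bdF} with $\theta=\alpha$, and its limit is $a_*$ by Lemma \ref{lem:Q}.
\end{proof}

\subsection{Inversion of $\cL$}

Write $X=(t,r,z)$, $Y=(t',r',z')$, $\vr'=\vr(Y)$ and $dY=r'^{D-1}dr'dz'dt'$. With $s=t-t'$, the heat kernel of $\cL$ is $0$ for $s\leq0$, and for $s>0$ it is
\be\label{kernel}
K(X;Y)=\frac{c}{s^{\frac{D+k}2}}\int_0^\pi\exp\Big(-\frac{r^2+r'^2-2rr'\cos\vartheta+|z-z'|^2}{4s}\Big)\sin^{D-2}\vartheta\,d\vartheta .
\ee
The constant is such that $\int Kr'^{D-1}dr'dz'=1$.

The kernel is even in $r$ and parabolically homogeneous of degree $-D-k$. For $\vr'=1$ it is smooth in $X$ on $\{\vr\leq\frac12\}$, uniformly in $Y$. Let $K_i(X;Y)$ be the part of degree $i$ of its Taylor expansion at $X=0$. Then $\cL K_i=0$ and, by scaling,
\be\label{taylor}
|K_i|\lesssim\frac{(\vr/\vr')^i}{\vr'^{D+k}},\qquad\text{and}\qquad\Big|K-\sum_{i\leq N}K_i\Big|\lesssim\frac{(\vr/\vr')^{N+1}}{\vr'^{D+k}}\ \text{ if }\vr'\geq2\vr.
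\ee
Let $N\geq2$. Let $G$ be bounded and supported in $\{t<0,\ \vr<1\}$, with $\int\vr'^{-D-k-N}|G|\,dY<\infty$. We define
$$
\cG_NG(X):=\int\Big(K-\sum_{i\leq N}K_i\Big)(X;Y)\,G(Y)\,dY.
$$
This is the Duhamel solution minus a polynomial in the kernel of $\cL$. So it is bounded on $\{t<0,\ \vr<1\}$, and $\cL\cG_NG=G$ in $\{r>0\}$.

\begin{lemma}[Bounds for the inverse]\label{lem:G}
For such $G$,
\be\label{G0}
\Big|\cG_NG-\int_{\vr'\leq2\vr}(K-K_N)G\,dY\Big|\lesssim\int\min\Big\{\Big(\frac\vr{\vr'}\Big)^{N-1},\Big(\frac\vr{\vr'}\Big)^{N+1}\Big\}\frac{|G|\,dY}{\vr'^{D+k}}.
\ee
Moreover, let $N<\nu'<N+1$.

\noindent(i) If $|G|\leq\vr^{\nu'-2}$, then $|\cG_NG|\lesssim\vr^{\nu'}$.

\noindent(ii) If $0<\theta<D-2$ and $|G|\leq\vr^{\nu'+\theta}r^{-2-\theta}$, then $|\cG_NG|\lesssim\vr^{\nu'+\theta}r^{-\theta}$.
\end{lemma}

\begin{proof}
The bound \eqref{G0} follows from \eqref{taylor}. In both (i) and (ii), the integral of $\vr'^{-D-k}|G|$ over $\{\rho\leq\vr'\leq2\rho\}$ is $O(\rho^{\nu'})$. Summing over dyadic $\rho$, the right hand side of \eqref{G0} and the term with $K_N$ are $O(\vr^{\nu'})$.

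There remains $\int_{\vr'\leq2\vr}K|G|\,dY$. In case (i) it is $O(\vr^{\nu'})$, because the time interval has length at most $4\vr^2$. In case (ii) we use
$$
\cL(r^2+\epsilon)^{-\theta/2}\geq\theta(D-2-\theta)(r^2+\epsilon)^{-1-\theta/2}.
$$
Duhamel's formula and the limit $\epsilon\to0$ give $\int Kr'^{-2-\theta}dY\lesssim r^{-\theta}$, which concludes.
\end{proof}

\section{The approximate blow-up profile}\label{sec:app}

\subsection{Choice of the scales}

We treat two cases together. In each we define the scale $\lambda$, the radius $r_0$ of an inner tube and a tolerance $\delta$, all functions of $(t,z)$. We also define constants $\nu,N,\kappa,\eta$ and a polynomial $H$ with $\cL H=0$.

\medskip\noindent\emph{Case I: $p>p_{JL}(n)$ and $a$ is admissible.} By \eqref{adm} we can fix $\theta\in(0,\theta_0)$ and $\epsilon>0$ such that
$$
\epsilon_1:=\frac\nu\alpha-1-\sigma-\epsilon>\frac\sigma\theta,\qquad\nu':=\nu+\theta\Big(\frac\nu\alpha-1\Big)\notin\mathbb N.
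$$
Let $N$ be the integer part of $\nu'$, $\eta:=\frac14$, $0<\kappa<\min(1,2\epsilon,\theta\epsilon_1-\sigma,\kappa_0\epsilon_1)$, and
$$
\lambda:=a^{1/\alpha},\qquad r_0:=\vs^{1+\sigma+\epsilon},\qquad\delta:=\vs^\kappa,\qquad H:=a_*\sum_{i\geq0}\frac{r^{2i}(\partial_t-\Delta_z)^ia}{\prod_{l=1}^i2l(2l+D-2)}.
$$
All the monomials of $a$, hence of $H$, have degree at least $\nu$. So $|H|\lesssim\vr^\nu$ and $|H-a_*a|\lesssim r^2\vr^{\nu-2}$. For $r\geq r_0/10$ one has $r\gtrsim\vr^{1+\sigma+\epsilon}$, that is $\vr^{\nu/\alpha}/r\lesssim\vr^{\epsilon_1}$.

\medskip\noindent\emph{Case II: $p=p_{JL}(n)$, $k=0$, $c>0$ and $\ell>\alpha/2$ is an integer.} Here $D=2$. Let $\beta:=\frac\alpha{2\ell-\alpha}$, $\nu=N:=2\ell$, $0<\kappa<\min(1,2\ell-\alpha)$, and
$$
\lambda:=c\big(|t|^\ell\tau^{-1-\beta}\big)^{1/\alpha},\qquad r_0:=|t|^{1/2}\tau^{-2},\qquad\delta:=\tau^{-1/2},\qquad H:=0.
$$
We fix $\eta>0$ with $1-2\eta>\frac{2\beta}{2\beta+1}$. For $r\geq r_0/10$ one has $r\gtrsim\vr|\log\vr|^{-2}$.

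\medskip
In both cases $\delta$, $r_0/\vs$ and $\lambda/r_0$ tend to $0$ with $\vs$, and $\lambda,r_0,\delta$ are bounded below by a power of $\vs$. By Lemma \ref{lem:Q} and the above, for small $\vr$,
\be\label{common}
g_{\lambda e^\delta}\lesssim\vs^\nu,\qquad\text{and}\qquad\vr^\nu r^{-\alpha}\lesssim\vr^\kappa\ \text{ for }r\geq r_0/10.
\ee
Moreover
\be\label{slow}
|\partial_t\log\lambda|+|\nabla_z^2\log\lambda|+|\nabla_z\log\lambda|^2=o(\delta/r_0^2)\qquad\text{as }\vs\to0,
\ee
since the left hand side is $O(\vs^{-2-2\sigma})$ in Case I and $O(|t|^{-1})$ in Case II.

\begin{proposition}[Approximate profile of infinite order]\label{pr:app}
In both cases there are $R_1>0$ and a smooth positive function $\bar u(t,x)$ on $\{t<0,\ \vr<R_1\}$ such that $\partial_t\bar u-\Delta\bar u-\bar u^p=O(\vr^\infty)$ and
\be\label{appbd}
Q_{\lambda e^\delta}\leq\bar u\leq Q_{\lambda e^{-\delta}}\ \text{ for }r\leq r_0,\qquad|\bar u-U|\lesssim\vr^\kappa U\ \text{ for }r\geq r_0.
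\ee
\end{proposition}

\subsection{Matching at the border of the tube}

Let $\cB:=\{(t,r,z):t<0,\ r>0,\ \vr<R\}$, with $R$ small. Fix $C_0\geq1$ with $|H|\leq\frac12C_0\vr^\nu$ for $\vr\leq1$, and set
$$
h^\pm:=g_{\lambda e^{\pm\delta}}\ \text{ for }r<r_0,\qquad h^\pm:=\pm C_0\vr^\nu\ \text{ for }r\geq r_0.
$$
Let $\mathcal K:=\{\hat h\in L^1(\cB):h^-\leq\hat h\leq h^+\}$. By \eqref{common}, its elements satisfy $|\hat h|\lesssim\vr^\nu$ and $|\hat h|\leq c_\infty r^\alpha$. For $\hat h\in\mathcal K$ we define
\be\label{defh}
G:=F(r,\hat h)\mathbf 1_{\cB},\qquad h:=H-\cG_NG.
\ee
The function $G$ is bounded, by \eqref{bdF} and $\alpha>2$. The next proof also shows that $\vr^{-D-k-N}G$ has an integrable majorant independent of $\hat h$.

\begin{lemma}[Matching]\label{lem:match}
If $R$ is small enough, then for all $\hat h\in\mathcal K$ one has in $\cB$
\be\label{match}
|h|\leq C_0\vr^\nu\ \text{ for }r\geq r_0,\qquad g_{\lambda e^{-(1-2\eta)\delta}}\leq h\leq g_{\lambda e^{(1-2\eta)\delta}}\ \text{ for }r=r_0.
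\ee
\end{lemma}

\begin{proof}
Set $A:=a_*\lambda^\alpha$.

\step1 Case I. By \eqref{bdF}, $G\lesssim\vr^{\nu'+\theta}r^{-2-\theta}$. For $r\geq r_0$, Lemma \ref{lem:G} (ii) gives
$$
|h-H|\lesssim\vr^\nu(\vr^{\nu/\alpha}/r)^\theta\lesssim\vr^{\nu+\theta\epsilon_1}.
$$
This proves the first bound. At $r=r_0$, using $a\gtrsim\vs^{\nu+\sigma}$,
$$
h=A\big(1+O(\vs^{2\epsilon})+O(\vs^{\theta\epsilon_1-\sigma})\big)=A(1+o(\delta)).
$$
As $\lambda/r_0\lesssim\vs^{\epsilon_1}$, Lemma \ref{lem:Q} gives $g_{\lambda e^{\pm(1-2\eta)\delta}}(r_0)=A\big(1\pm\alpha(1-2\eta)\delta+o(\delta)\big)$. The second bound follows.

\step2 Case II, the leading term. Split $G=G_1+G_2$ with $G_1:=G\mathbf 1_{r<r_0/10}$. By \eqref{bdF} with $\theta=\alpha$, on its support $G_2\lesssim\vr^{4\ell}r^{-\alpha-2}\lesssim\vr^{2\ell+\kappa-2}$. Thus $|\cG_NG_2|\lesssim\vr^{2\ell+\kappa}$ by Lemma \ref{lem:G} (i).

Let $I(t):=\int G_1(t,r)\,r\,dr$. The monotonicity of $F$ and Lemma \ref{lem:Z} (iii) give $I\lesssim A$. If $(t,r_0(t))\in\cB$, they give more precisely
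\be\label{mass}
|I(t)/A(t)-1|\leq\alpha\tau^{-1/2}+O(\tau^{-1}).
\ee
Hence the integral of $\vr'^{-2}G_1$ over $\{\rho\leq\vr'\leq2\rho\}$ is $O(\rho^{2\ell}|\log\rho|^{-1-\beta})$. For $G_1$, the right hand side of \eqref{G0} is therefore $O(\vr^{2\ell}|\log\vr|^{-1-\beta})$.

Let $r\geq r_0(t)$. Then $r\geq\frac23\vr|\log\vr^2|^{-2}$. On the part of the support of $G_1$ where $\vr'\leq2\vr$ one has $r'\leq\frac14\vr|\log\vr^2|^{-2}\leq r/2$. By \eqref{kernel},
$$
\int_{\vr'\leq2\vr}KG_1\,dY\lesssim\frac{\vr^{2\ell}}{|\log\vr|^{1+\beta}}\int_0^{4\vr^2}e^{-\frac{r^2}{16s}}\frac{ds}s\lesssim\frac{\vr^{2\ell}\log|\log\vr|}{|\log\vr|^{1+\beta}}.
$$
We have shown that for $r\geq r_0$,
\be\label{lead}
h=\int_{\vr'\leq2\vr}K_{2\ell}\,G_1\,dY+O\Big(\frac{\vr^{2\ell}\log|\log\vr|}{|\log\vr|^{1+\beta}}\Big).
\ee
By \eqref{taylor} the integral is $O(\vr^{2\ell}|\log\vr|^{-\beta})$. This proves the first bound in \eqref{match}.

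\step3 Case II, the value at $r=r_0$. For $r=r'=0$ the kernel is $\frac1{2(|t'|-|t|)}$, whose term of degree $2\ell$ is $\frac12|t|^\ell|t'|^{-\ell-1}$. By homogeneity and smoothness, for $r=r_0(t)$ one has in \eqref{lead}
$$
K_{2\ell}=\tfrac12|t|^\ell|t'|^{-\ell-1}\big(1+O(\tau^{-2})\big).
$$
The times $t'<t$ contribute $O(A)$. Thus
$$
h(t,r_0)=\frac{|t|^\ell}2\int_t^0\frac{I(t')}{|t'|^{\ell+1}}\,dt'+O(A\log\tau).
$$
We insert \eqref{mass} and integrate in $\tau'=-\log|t'|$, using $\int_\tau^\infty\tau'^{-1-\beta}d\tau'=\tau^{-\beta}/\beta$ and the same formula for $\beta+\frac12$. The result is
$$
\Big|\frac{2\beta}{A\tau}h(t,r_0)-1\Big|\leq\frac{2\beta}{2\beta+1}\,\alpha\delta+O\Big(\frac{\log\tau}\tau\Big).
$$
On the other hand $\log(r_0/\lambda)=\frac\tau{2\beta}+O(\log\tau)$, so Lemma \ref{lem:Q} gives
$$
\frac{2\beta}{A\tau}\,g_{\lambda e^{\pm(1-2\eta)\delta}}(r_0)=1\pm(1-2\eta)\alpha\delta+O\Big(\frac{\log\tau}\tau\Big).
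$$
The second bound in \eqref{match} follows from the choice of $\eta$.
\end{proof}

\subsection{Construction}

\begin{proof}[Proof of Proposition \ref{pr:app}]
\textbf{step 1} The truncated problem. Consider the map $\hat h\mapsto\max(h^-,\min(h,h^+))$ from $\mathcal K$ to itself, with $h$ given by \eqref{defh}. It is continuous in $L^1(\cB)$ by dominated convergence. The functions $h$ and $\cL h$ are bounded uniformly in $\hat h$. Interior parabolic estimates then make the $h$ equicontinuous on compact subsets of $\cB$, so the map has relatively compact image. By Schauder's theorem it has a fixed point $\hat h$.

The associated $h$ is bounded and solves $\cL h=-F(r,\hat h)$. By \eqref{match}, $\hat h=h$ in a neighborhood of $\{r\geq r_0\}$. In particular $F(r,\hat h)$ is locally H\"older continuous and $h$ is a classical solution in $\cB$. Set $u:=U-r^{-\gamma}h$. For $r\geq r_0$ it solves the equation, and $|u-U|\lesssim\vr^\kappa U$ by \eqref{common}.

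\step2 An exact solution in the tube. For $r\leq r_0$ let
$$
\psi:=\delta\Big(1-\eta-\eta\frac{r^2}{r_0^2}\Big),\qquad\mu_\pm:=\lambda e^{\pm\psi}.
$$
One has $|\partial_t\psi|+|\Delta_z\psi|\lesssim\delta\vs^{-2}$ and $|\nabla\psi|\lesssim\delta/r_0$. By \eqref{slow}, the bracket in \eqref{barrier} for $\phi=\log\mu_\pm$ equals
$$
\pm2\eta(n-2b)\frac\delta{r_0^2}+o\Big(\frac\delta{r_0^2}\Big),\qquad\text{and}\qquad n-2b\geq D\geq2.
$$
So for $R$ small, $Q_{\mu_+}$ is a subsolution and $Q_{\mu_-}$ is a supersolution in
$$
\mathcal T:=\{(t,x):r<r_0,\ |z|<R/2,\ -R^2/4<t<0\}.
$$
By \eqref{match}, $Q_{\mu_+}\leq u\leq Q_{\mu_-}$ at $r=r_0$. Choose continuous data on the parabolic boundary of $\mathcal T$ which are radial in $x'$, lie between these two barriers, and equal $u$ at $r=r_0$. The variable $x'/r_0$ turns $\mathcal T$ into a cylinder over a convex domain, with smooth coefficients for $t<0$. The method of sub- and supersolutions (see \cite{Lie} for the linear theory) gives a solution $v$ of $\partial_tv=\Delta v+v^p$ in all of $\mathcal T$ with these data, and
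\be\label{sandwich}
Q_{\mu_+}\leq v\leq Q_{\mu_-}.
\ee
It is positive, hence smooth, and it is radial in $x'$ by uniqueness.

\step3 The two solutions agree to infinite order. Let $\tilde h:=r^\gamma(U-v)$ and $e:=h-\tilde h$. Then $e$ is bounded, vanishes at $r=r_0$, and $\cL e=F(r,\tilde h)-F(r,\hat h)$. Since $h^-\leq\tilde h\leq h^+$, one has $e(\hat h-\tilde h)\geq0$. The monotonicity of $F$ then gives $e\,\cL e\leq0$.

Given $M$, let $B:=\vs^M(2-r^2/r_0^2)$. In the tube,
$$
\cL B\geq\vs^M\big(2Dr_0^{-2}-C_M\vs^{-2}\big)>0\qquad\text{for }\vs\leq R_M,
$$
where $0<R_M<R/2$ is small. Also $\cL\log(1/r)=(D-2)r^{-2}\geq0$. Take $C$ with $|e|\leq CB$ on $\{\vs=R_M\}$. For $\epsilon'>0$, the function $\pm e-CB-\epsilon'\log(1/r)$ is negative near $r=0$ and on the rest of the parabolic boundary of $\{0<r<r_0,\ \vs<R_M\}$. Where it is positive, its image by $\cL$ is negative. The maximum principle shows that it is nonpositive. Letting $\epsilon'\to0$, we get $e=O(\vs^\infty)$.

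\step4 Patching. Let $r_0/4\leq r\leq r_0$. By \eqref{sandwich}, \eqref{gap} and $\psi\leq(1-\eta)\delta$, the distance from $\tilde h$ to $h^\pm$ is $\gtrsim\delta\lambda^\alpha$, which exceeds a power of $\vs$. By step 3, $\hat h=h$ in this region for small $\vs$. So for $\vr<R_1$, with $R_1$ small, $u$ is a smooth positive solution on $\{r>r_0/4\}$.

For $r_0/4<r<r_0$ the solutions $u$ and $v$ lie in $(0,U)$ and differ by $O(\vs^\infty)$. Interior estimates at the scale $r_0$ give $\nabla(u-v)=O(\vs^\infty)$ for $r_0/3\leq r\leq2r_0/3$. Therefore
$$
\bar u:=\chi(3r/r_0)\,v+\big(1-\chi(3r/r_0)\big)u
$$
solves the equation up to $O(\vr^\infty)$ and satisfies \eqref{appbd}.
\end{proof}

\section{Main proposition and proof of the theorems}\label{sec:main}

\subsection{The main proposition}

Given distinct points $x_1,\dots,x_J\in\Omega$, we now set
$$
\vr(t,x)^2:=|t|+\min\big(\tfrac14,|x-x_1|^2,\dots,|x-x_J|^2\big).
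$$
Near each $x_j$ this agrees with the previous notation.

\begin{proposition}[Existence of an exact solution]\label{pr:main}
Let $p>1$ and $0<T_0\leq\frac12$. Let $\bar u$ be smooth on $[-T_0,0)\times\Omega$ and supported in a fixed compact subset of $\Omega$. Assume:
\begin{itemize}
\item[(a)] $E:=\partial_t\bar u-\Delta\bar u-f(\bar u)=O(\vr^\infty)$.
\item[(b)] $|\bar u|^{p-1}\lesssim\vr^{-2L}$ for some $L\geq1$.
\item[(c)] In a ball $B_j$ centered at $x_j$, for some orthonormal coordinates $x-x_j=(x',z)\in\R^{n_j}\times\R^{d-n_j}$ with $n_j\geq3$,
$$
p|\bar u|^{p-1}\leq\frac{(n_j-2)^2}{4|x'|^2}+\frac C{\vr^2}.
$$
\item[(d)] For each $j$ and almost every $y\in\R^d$, $|t||\bar u(t,x_j+\sqrt{|t|}\,y)|^{p-1}$ has a limit as $t\to0$.
\end{itemize}
Then for every $N$ and every small enough $T>0$, the equation $\partial_tu=\Delta u+f(u)$ has a solution on $[-T,0)\times\Omega$, vanishing on $\partial\Omega$, with
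$$
|u-\bar u|\leq\vr^N.
$$
The function $(u-\bar u)(-T)$ is smooth and supported within distance $C_N\sqrt T$ of the $x_j$.
\end{proposition}

This is proved in Section \ref{sec:proof}.

\subsection{End of the proof of Theorems \ref{thm1} and \ref{thm2}}

At each $x_j$ let $\bar u_j$ be given by Proposition \ref{pr:app}. For Theorem \ref{thm2} we use Case I. For Theorem \ref{thm1} with $p>p_{JL}$ we use Case I with $n=d$, $a=c_j^\alpha(-t)^{\ell_j}$, $\nu=2\ell_j$ and $\sigma=0$. For $p=p_{JL}$ we use Case II, which gives \eqref{law} since $1+\beta=\frac{2\ell}{2\ell-\alpha}$. Fix a small $R_2$ and set, for $-R_2^2\leq t<0$,
$$
\bar u(t,x):=\sum_j\iota_j\,\chi(|x-x_j|/R_2)\,\bar u_j(t,x-x_j).
$$

\noindent\emph{Verification of the hypotheses.} The bound (b) follows from \eqref{appbd}, since $\lambda$ and $r_0$ exceed a power of $\vs$. Where the cut-offs vary, $\vr\approx1$, the function $\bar u_j$ is bounded, and so is $\nabla\bar u_j$ by interior estimates. This gives (a).

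For $r\leq r_0$, (c) holds because $p\bar u_j^{p-1}\leq pU^{p-1}=\frac{(n-2)^2-\triangle}{4r^2}$. For $r\geq r_0$ there is an additional term $O(\vr^\kappa r^{-2})$. In Case I it is absorbed by $\triangle>0$. In Case II it is $O(\vr^{-2})$, because $r\gtrsim\vr|\log\vr|^{-2}$. Finally, as $r_0/\vs\to0$, the limit in (d) is $U(|y'|)^{p-1}$ for $y'\neq0$.

\medskip\noindent\emph{Profile and speed.} Apply Proposition \ref{pr:main} with $N=1$. The solution $u$ is bounded away from the $x_j$. Since $\bar u_j\geq1$ near $x_j$, the datum $u(-T)\in C_c^\infty(\Omega)$ is nonnegative when all the signs are positive.

We work near one point, with $x_j=0$ and $\iota_j=1$. One has $Q_\lambda\approx(r+\lambda)^{-m}$. We combine \eqref{appbd} with the decay of $Z$ for $r\leq r_0$, and with \eqref{common} for $r\geq r_0$. This gives
\be\label{profile}
|u-Q_\lambda|\lesssim\Big(\frac{\delta\lambda}{r+\lambda}+\vr^\kappa\Big)(r+\lambda)^{-m}.
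\ee
Hence $u/Q_\lambda\to1$ as $\vr\to0$. After a translation in time by $T$, this proves Theorem \ref{thm2}, and Theorem \ref{thm1} up to (i).

\medskip\noindent\emph{Sobolev norms.} Now $n=d$, $t$ is close to $0$, and constants may depend on $T$. Let $\rho:=r+\lambda(t)$. Since $\lambda$ exceeds a power of $|t|$, the bracket in \eqref{profile} is $\lesssim\Theta:=\delta\lambda/\rho+\rho^{\kappa'}$ for some $\kappa'>0$.

As $|\lambda'|\lesssim|t|^{-1/2}$, one has $|\lambda(t)-\lambda(t')|\lesssim|t-t'|^{1/2}$. So $u\approx\rho^{-m}$ on the backward parabolic cylinder of radius $c\rho$ at $(t,x)$, for $c$ small. After rescaling, $u$ takes its values in a compact subset of $(0,+\infty)$, where $f$ is smooth. Thus $|\nabla^lu|\lesssim\rho^{-m-l}$ for all $l$, and the same holds for $Q_\lambda$. Interpolating with \eqref{profile},
$$
|\nabla^l(u-Q_\lambda)|\lesssim\Theta^{1/2}\rho^{-m-l}\qquad\text{for all }l.
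$$
Use a partition of unity adapted to the sets $\{\rho\approx\rho_i\}$, where $\rho_i:=2^i\lambda\lesssim1$ and $i\geq0$. For every $s\geq0$ we obtain
\be\label{dyadic}
\|\chi_j(u-Q_\lambda)\|_{\dot H^s}\lesssim\sum_i\big(\delta2^{-i}+\rho_i^{\kappa'}\big)^{1/2}\rho_i^{s_c-s},\qquad\|\chi_ju\|_{\dot H^s}\lesssim\sum_i\rho_i^{s_c-s}.
\ee
The first bound gives (ii) by dominated convergence, and the second gives (iii).

By \eqref{dyadic}, $\chi_j(u-Q_\lambda)$ is bounded in $H^{s_c}$. Let $U^\lambda:=(\chi_j-\chi_j(\cdot/\lambda))U$. As $|\chi_jQ_\lambda-U^\lambda|\lesssim\lambda\rho^{-m-1}$, the same argument bounds $\chi_jQ_\lambda-U^\lambda$ in $H^{s_c}$. The Fourier transform $\varphi$ of $\chi_jU$ is bounded, and $\varphi(\xi)=c|\xi|^{m-d}(1+O(|\xi|^{-1}))$ at infinity, with $c=c(d,p)\neq0$. The Fourier transform of $U^\lambda$ is $\varphi(\xi)-\lambda^{d-m}\varphi(\lambda\xi)$. Since $2s_c=d-2m$,
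$$
\|U^\lambda\|_{H^{s_c}}^2=c^2\int_{1\leq|\xi|\leq1/\lambda}|\xi|^{-d}d\xi+O(1)=c^2|\mathbb S^{d-1}||\log\lambda|+O(1).
$$
As $|\log\lambda|=\frac\ell\alpha\tau(1+o(1))$, this is (iv).\qed

\subsection{Proof of Corollary \ref{cor}}

Take $n=d-1$. Choose the integer $i\in(j,2j]$ such that $q-i/j$ is an integer. Then $l:=q-2i-i/j$ is a nonnegative integer if $C_*\geq6$. Define the polynomials
$$
P:=\big(z^{2j}-(-t)^i\big)^2+t^{2i}z^2,\qquad a:=(z^2-t)^lP.
$$
For $t<0$ and $z^2=s|t|^{i/j}$,
$$
P=|t|^{2i}\big[(s^j-1)^2+s|t|^{i/j}\big].
$$
So $\min_zP=|t|^{2i+i/j}(1+o(1))$, and $s=1$ realizes this equivalent. One has $(z^2-t)^l\geq|t|^l$, with asymptotic equality at $s=1$ because $i>j$. Hence $\min_za=|t|^q(1+o(1))$.

If $z^2\leq2|t|$, this gives $a\gtrsim\vs^{2q}$. If $z^2\geq2|t|$, then $P\geq z^{4j}/4$, so again $a\gtrsim\vs^{2l+4j}\geq\vs^{2q}$. Also $a\lesssim\vs^{2l+4j}$. The bounds on $a$ in \eqref{adm} thus hold with
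$$
\sigma=4(i-j)+2i/j\leq8j,\qquad\nu=2q-\sigma.
$$
So $a$ is admissible if $C_*$ is large enough. Theorem \ref{thm2} with $J=1$ gives $\|u\|_{L^\infty}=(\min_za)^{-m/\alpha}(1+o(1))$, as claimed.\qed

\section{Proof of Proposition \ref{pr:main}}\label{sec:proof}

Increasing $N$, we may assume $N\min(1,p-1)\geq2L$. Set $N_1:=N+Ld$. Constants may depend on $N$ but not on $T$. We shrink the balls $B_j$ so that they have disjoint closures in $\Omega$ and $\vr^2=|t|+|x-x_j|^2$ on $B_j$. We fix $\chi_j\in C_c^\infty(B_j)$ equal to $1$ near $x_j$.

\subsection{Choice of the initial datum}

Let $\mathcal H:=L^2(\R^d,e^{-|y|^2/4}dy)$, $\mathcal A:=\Delta-\frac12y\cdot\nabla$, and
$$
W_j(\tau,y):=|t|\,\big(p|\bar u|^{p-1}\mathbf 1_{B_j}\big)(t,x_j+\sqrt{|t|}\,y).
$$
Let $S(\tau',\tau)$ be the propagator on $\mathcal H^J$ of the system $\partial_\tau\varepsilon^j=(\mathcal A+W_j)\varepsilon^j$, $1\leq j\leq J$. The norm of $\mathcal H^J$ is written $\|\cdot\|$. By (b), (c), (d) and Lemma \ref{lem:S}, $S(\tau',\tau)$ is uniformly bounded for $0\leq\tau'-\tau\leq1$, and $S(\tau+1,\tau)$ converges in operator norm to a compact self-adjoint operator $S$.

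Fix $N_2\geq N_1/2+1$ such that $\pm e^{-N_2}$ are not eigenvalues of $S$. Let $\Pi$ be the spectral projector on the eigenvalues of modulus larger than $e^{-N_2}$. It has finite rank. By density there is a finite dimensional space $\mathcal E\subset C_c^\infty(\R^d)^J$ which $\Pi$ maps isomorphically onto the range of $\Pi$.

Let $[w]:=\max(-\vr^N,\min(w,\vr^N))$. For $\xi\in\mathcal E$ and $T$ small, let $w$ solve the Dirichlet problem
\be\label{eqw}
\partial_tw=\Delta w+f(\bar u+[w])-f(\bar u)-E,\qquad w(-T,x)=\sum_j\xi^j\Big(\frac{x-x_j}{\sqrt T}\Big).
\ee
The nonlinearity is globally Lipschitz in $w$ on compact subintervals of $[-T,0)$. So $w$ exists on $[-T,0)$ and depends continuously on $\xi$. Set
$$
\varepsilon^j(\tau,y):=(\chi_jw)(t,x_j+\sqrt{|t|}\,y),\qquad t_i:=-Te^{-i},\qquad\varepsilon_i:=\varepsilon(\tau(t_i))\in\mathcal H^J.
$$
Then $\varepsilon_0=\xi$. Let $e_i:=\varepsilon_{i+1}-S\varepsilon_i$, and let $\hat e_i$ be the nearest point to $e_i$ in the closed ball of center $0$ and radius $|t_i|^{N_2}$. The map
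$$
\xi\mapsto-(\Pi|_{\mathcal E})^{-1}\sum_{i\geq0}S^{-i-1}\Pi\hat e_i(\xi)
$$
is continuous on $\mathcal E$, with values in a ball of radius $CT^{N_2}$. By Brouwer's theorem it has a fixed point $\xi$, which we keep from now on. As $\mathcal E$ is finite dimensional, $w(-T)$ has the announced support, and
\be\label{init}
|w(-T)|\lesssim T^{N_2}\leq T\vr^{N_1}.
\ee
Define $\hat\varepsilon_0:=\xi$ and $\hat\varepsilon_{i+1}:=S\hat\varepsilon_i+\hat e_i$. The choice of $\xi$ gives
$$
\Pi\hat\varepsilon_i=-\sum_{l\geq i}S^{i-l-1}\Pi\hat e_l,\qquad(1-\Pi)\hat\varepsilon_i=S^i(1-\Pi)\xi+\sum_{l<i}S^{i-l-1}(1-\Pi)\hat e_l.
$$
Summing geometric series,
\be\label{hat}
\|\hat\varepsilon_i\|\lesssim|t_i|^{N_2}.
\ee

\subsection{The trapped regime}

Let $t^*$ be the supremum of the $t<0$ such that $|w|\leq\vr^N$ on $[-T,t]\times\Omega$. By \eqref{init}, $t^*>-T$. If $t^*=0$, then $u:=\bar u+w$ is the desired solution. We assume $t^*<0$ and work on $[-T,t^*]$, where
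\be\label{lin}
\partial_tw=\Delta w+Vw-E,\qquad V:=\int_0^1f'(\bar u+sw)\,ds.
\ee
For $|b|\leq1$ one has $|f'(a+b)-f'(a)|\lesssim(1+|a|^{p-1})|b|^{\min(1,p-1)}$. By (b) and the choice of $N$,
\be\label{V}
\big|V-p|\bar u|^{p-1}\big|\lesssim1.
\ee

\begin{lemma}[Decay in the self-similar zone]\label{lem:gauss}
For $T$ small, $\|\varepsilon(\tau)\|\lesssim|t|^{N_2}$ for all $t\in[-T,t^*]$.
\end{lemma}

\begin{proof}
Near the support of $\nabla\chi_j$, the functions $w$, $V$ and $E$ are bounded and $w(-T)=0$. So $\nabla w$ is bounded there. The commutator $[\Delta,\chi_j]w$ is thus bounded and supported in $|y|\gtrsim|t|^{-1/2}$, and its norm in $\mathcal H$ is $O(e^{-c/|t|})$. With (a), \eqref{lin} and \eqref{V} we get
$$
\partial_\tau\varepsilon^j=(\mathcal A+W_j)\varepsilon^j+G^j,\qquad\|G\|\lesssim|t|\,\|\varepsilon\|+|t|^{N_2+1}.
$$
Duhamel's formula and Gronwall's lemma give
\be\label{onestep}
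\|\varepsilon(\tau)\|\lesssim\|\varepsilon_i\|+|t_i|^{N_2+1}\qquad\text{for }t_i\leq t\leq\min(t_{i+1},t^*).
\ee
If $t_{i+1}\leq t^*$, they also give $\|e_i\|\leq o(1)\big(\|\varepsilon_i\|+|t_i|^{N_2}\big)$, where $o(1)\to0$ as $T\to0$, uniformly in $i$.

Suppose $t_{i+1}\leq t^*$ and $\varepsilon_i=\hat\varepsilon_i$. By \eqref{hat}, $\|e_i\|\leq|t_i|^{N_2}$ for $T$ small. So $e_i=\hat e_i$ and $\varepsilon_{i+1}=\hat\varepsilon_{i+1}$. By induction $\varepsilon_i=\hat\varepsilon_i$ whenever $t_i\leq t^*$, and we conclude by \eqref{hat} and \eqref{onestep}.
\end{proof}

\begin{lemma}[Weighted energy estimate]\label{lem:energy}
For $T$ small, $\int_\Omega w^2\vr^{-2N_1}dx\lesssim T$ for all $t\in[-T,t^*]$.
\end{lemma}

\begin{proof}
Take smooth functions with $\sum_{j=0}^J\zeta_j^2=1$, where $\zeta_0$ vanishes near the $x_j$ and $\zeta_j$ is supported in $B_j$ for $j\geq1$. Apply Hardy's inequality in $x'$ to $\zeta_j\phi$ for $j\geq 1$. By (b), (c) and \eqref{V}, there is $C_1$ such that
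\be\label{hardy}
\int V\phi^2\leq\int|\nabla\phi|^2+C_1\int\vr^{-2}\phi^2\qquad\text{for all }\phi\in H^1_0(\Omega).
\ee
Let $s:=|t|/\vr^2\in(0,1]$ and $\omega:=\vr^{-N_1}e^{Ms}$, with $M:=C_1+N_1/2+N_1^2+1$. Then
$$
\partial_t\log\omega=\frac{N_1/2-M(1-s)}{\vr^2},\qquad|\nabla\log\omega|\leq\frac{N_1+2Ms}\vr.
$$
Multiply \eqref{lin} by $w\omega^2$ and apply \eqref{hardy} to $\phi=w\omega$:
\begin{align*}
\frac12\frac d{dt}\int w^2\omega^2&=-\int|\nabla(w\omega)|^2+\int\big(V+|\nabla\log\omega|^2+\partial_t\log\omega\big)w^2\omega^2-\int Ew\omega^2\\
&\leq\int\Big[C_1+\frac{N_1}2+(N_1+2Ms)^2-M(1-s)\Big]\frac{w^2\omega^2}{\vr^2}+C.
\end{align*}
For the last term we used (a), $|w|\leq1$ and the compact support of $E$.

The bracket is bounded, and it is negative for $s\leq s_0$, for some $s_0>0$ independent of $T$. The set $\{s>s_0\}$ lies in the balls $|x-x_j|\lesssim\sqrt{|t|}$, where $\chi_j=1$ and $\vr^2\approx|t|$. By Lemma \ref{lem:gauss} it contributes at most $C|t|^{-N_1-1}\|\varepsilon\|^2\lesssim1$. Hence $\frac d{dt}\int w^2\omega^2\leq C$. Integrating in time and using \eqref{init} ends the proof.
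\end{proof}

\subsection{End of the proof of Proposition \ref{pr:main}}

Let $(\bar t,\bar x)\in(-T,t^*]\times\Omega$, $\bar\vr:=\vr(\bar t,\bar x)$ and $\rho:=\bar\vr^L/4$. Consider the cylinder $\{|x-\bar x|<\rho,\ \bar t-\rho^2<t\leq\bar t\}$. On it $\vr\approx\bar\vr$ and, for $t\geq-T$, $V\lesssim\rho^{-2}$. Extend $w$ by $0$ outside $\Omega$. By \eqref{lin} and (a), for $t>-T$ one has in the weak sense
$$
(\partial_t-\Delta)|w|\leq C\rho^{-2}|w|+C\bar\vr^{N_1}.
$$
For $C'$ large, the function
$$
\Big(e^{-C(t-\bar t+\rho^2)/\rho^2}|w|-C'\bar\vr^{N_1}(t+2T)\Big)_+
$$
is therefore subcaloric in the part $t>-T$ of the cylinder. If the cylinder reaches $t=-T$, this function vanishes there by \eqref{init}, and we extend it by $0$ to earlier times. The mean value inequality and Lemma \ref{lem:energy} give
$$
|w(\bar t,\bar x)|\lesssim\rho^{-d/2}\sqrt T\,\bar\vr^{N_1}+T\bar\vr^{N_1}\lesssim\sqrt T\,\bar\vr^N.
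$$
For $T$ small we obtain $|w|\leq\frac12\vr^N$ on $[-T,t^*]\times\Omega$. Now $w$ is continuous in time with values in $L^\infty$, and $\vr^2\geq|t|$. So the bound $|w|\leq\vr^N$ persists beyond $t^*$, a contradiction. Hence $t^*=0$ and Proposition \ref{pr:main} is proved.\qed

\appendix
\section{The limit of the linearized flow}\label{app}

The following lemma allows the sharp constant in Hardy's inequality, which is needed when $p=p_{JL}$.

\begin{lemma}\label{lem:S}
Let $3\leq n\leq d$, $y=(y',y'')\in\R^n\times\R^{d-n}$ and $W^*:=\frac{(n-2)^2}{4|y'|^2}+C$. Let $W(\tau,y)$ be measurable and bounded on bounded time intervals, with $0\leq W\leq W^*$. Assume that $W(\tau,y)\to W_\infty(y)$ as $\tau\to+\infty$, for almost every $y$. Then the propagator $S(\tau',\tau)$ of $\partial_\tau\varepsilon=(\mathcal A+W)\varepsilon$ on $\mathcal H$ has norm at most $e^{C'(\tau'-\tau)}$. Moreover $S(\tau+1,\tau)$ converges in Hilbert--Schmidt norm to a self-adjoint operator.
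\end{lemma}

\begin{proof}
\textbf{step 1} The dominating operator. Consider the quadratic form of $-\mathcal A-W^*$ on $C_c^\infty(\{y'\neq0\})$. This space is a form core for $\mathcal A$, since $n\geq3$. On the spherical harmonics of degree $l$ in $y'$, conjugate by $|y'|^{s_l}$, where
$$
s_l:=-\tfrac{n-2}2+\sqrt{l(l+n-2)}.
$$
The form becomes $s_l/2-C$ plus the Ornstein--Uhlenbeck form in the radial dimension $n+2s_l\geq2$ and in $y''$. The latter is diagonalized by Laguerre and Hermite polynomials. So the min-max values are bounded below by the increasing rearrangement $(\mu_h)$ of the numbers
$$
i+\tfrac12(s_l+|\mathbf j|)-C,\qquad i,l\in\mathbb N,\quad\mathbf j\in\mathbb N^{d-n},
$$
each repeated as often as there are spherical harmonics of degree $l$. These are bounded below, which gives the bound on $S(\tau',\tau)$ by an energy estimate. Also $\sum_he^{-2\mu_h}<+\infty$.

\step2 Convergence. Let $P_s(y,\tilde y)>0$ be the symmetric kernel of $e^{s\mathcal A}$ with respect to the Gaussian measure. For any measurable $\tilde W\geq0$ on $[0,1]\times\R^d$, define a kernel with values in $[0,+\infty]$ by the Dyson series
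$$
\Gamma[\tilde W]:=\sum_{i\geq0}\int_{0<\tau_1<\dots<\tau_i<1}P_{1-\tau_i}\tilde W(\tau_i)P_{\tau_i-\tau_{i-1}}\cdots\tilde W(\tau_1)P_{\tau_1}\,d\tau_1\cdots d\tau_i.
$$
All its terms are nonnegative and nondecreasing in $\tilde W$. When $\tilde W$ is bounded, it is the kernel of the propagator from time $0$ to time $1$.

By step 1, the squared $L^2$ norm of $\Gamma[\min(W^*,M)]$ is at most $\sum_he^{-2\mu_h}$, for every $M$. By monotone convergence $\Gamma[W^*]$ is in $L^2$, and in particular it is finite almost everywhere. Dominated convergence in the series gives $\Gamma[W(\tau+\cdot)]\to\Gamma[W_\infty]$ almost everywhere. A second application gives the convergence in $L^2$. The limit is symmetric because $W_\infty$ does not depend on time.
\end{proof}

\end{document}
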